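\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,fullpage}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{fact}[thm]{Fact}
\newtheorem{ques}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\avg}{avg}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}
\title{Two-Sided Nearly Ramanujan Coverings of Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Consider a finite connected simple graph $G$ of maximum degree $\Delta$ whose universal covering tree has spectral radius $\rho$. Hall, Puder and Sawin proved that for every $r$, some $r$-covering of $G$ has no new eigenvalue above $\rho$. We control both ends of the spectrum: for every $r\ge2$, some $r$-covering has all its new eigenvalues at most $\bigl(1+O((\Delta+\log r)^{-1/60})\bigr)\rho$ in \emph{absolute value}. The error does not depend on the number of vertices of $G$.

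For $r=2$ this gives a signing of norm at most $(2+o(1))\sqrt{\Delta}$. Thus the Bilu--Linial conjecture, recently shown to be false, is asymptotically true. The best previous constant was $\sqrt5$.

We also show that for no even $r$ can the error be removed, and we give a short proof of the exact one-sided theorem which covers graphs with loops, as conjectured by Hall, Puder and Sawin.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Two-sided Ramanujan coverings}

In what follows $G$ is a finite connected graph with at least one edge. It may have loops and multiple edges unless it is called simple, and a loop contributes $2$ to the degree. We write $\Delta$ for the maximum degree and $\rho=\rho(G)$ for the spectral radius of the universal covering tree. If $\Delta\ge2$ then $\sqrt\Delta\le\rho\le2\sqrt{\Delta-1}$, and the upper bound is attained by regular graphs.

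The spectrum of an $r$-covering of $G$ contains that of $G$, and the remaining eigenvalues are called \textbf{new}. The covering is \textbf{Ramanujan} if they lie in $[-\rho,\rho]$, and \textbf{one-sided Ramanujan} if they are at most $\rho$. Marcus, Spielman and Srivastava \cite{MSS15} found one-sided Ramanujan $2$-coverings. Hall, Puder and Sawin \cite[Theorem 1.2]{HPS18} found one-sided Ramanujan $r$-coverings of every loopless graph, for every $r$. Unless $G$ is bipartite, these theorems give no control of the smallest new eigenvalue. The two-sided problem is raised in \cite[Question 6.2]{HPS18}.

For $r=2$ the new eigenvalues are those of a signed adjacency matrix of $G$. Bilu and Linial \cite{BL06} conjectured that every $d$-regular graph has a signing of norm at most $2\sqrt{d-1}$. This was disproved by Xu \cite{Xu26} for $d=3$ and by Beiruty \cite{Bei26a} for every $d\ge3$. Upper bounds of the form $K\sqrt{d-1}$ were obtained with $K=2\sqrt2$ by Ravichandran and Srivastava \cite{RS21}, with $K=(3+\sqrt5)/2$ by Lin and Zhou \cite{LZ26}, and with $K=1+\sqrt2$ and then $K=\sqrt5$ by Beiruty \cite{Bei26a,Bei26b}. The last is the best bound we know of, even as $d\to\infty$.

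For a \emph{fixed} graph and $r\to\infty$, Bordenave and Collins \cite{BC19} showed that a random $r$-covering has its new eigenvalues in $[-\rho-o(1),\rho+o(1)]$. Related results for random coverings, such as \cite{BvH24,MOP20}, also need some parameter of $G$ or of the covering to grow with the number of vertices of $G$.

Our main result is a two-sided theorem, for coverings of every degree, with the sharp leading constant and with no dependence on the size of $G$:

\begin{thm}\label{thm:main}
There is an absolute constant $C$ such that every connected simple graph of maximum degree $\Delta\ge2$ has, for every $r\ge2$, an $r$-covering all of whose new eigenvalues $\mu$ satisfy
\[
|\mu|\le\left(1+\frac{C}{(\Delta+\log r)^{1/60}}\right)\rho .
\]
\end{thm}

\begin{cor}\label{cor:BL}
Every simple graph of maximum degree at most $d$, where $d\ge2$, has a signing whose signed adjacency matrix has norm at most $2\sqrt{d-1}+O(d^{29/60})$.
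\end{cor}

The constant $2$ is optimal, since on a ball which is a tree all signings are equivalent, and there are $d$-regular graphs of arbitrarily large girth. Theorem \ref{thm:main} combines two results, which are proved by different methods.

\begin{thm}\label{thm:degree}
Let $G$ be simple, let $\Delta$ exceed a suitable absolute constant, and let $2\le r\le\exp(\Delta^{1/60})$. Then $G$ has an $r$-covering whose new eigenvalues are less than $(1+4\Delta^{-1/60})\rho$ in absolute value.
\end{thm}

\begin{thm}\label{thm:sheets}
There is an absolute constant $C$ with the following property. Let $G$ be any connected graph with $\Delta\ge2$, let $0<\theta\le1$, and suppose that
\[
\log r\ge C\,\theta^{-1}\log\Delta\,\log(\Delta/\theta).
\]
Then $G$ has an $r$-covering whose new eigenvalues are less than $\rho\cosh\theta$ in absolute value.
\end{thm}

For fixed $\Delta$, the error in Theorem \ref{thm:sheets} is $O((\log\log r/\log r)^2)$.

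One would like to remove the error altogether. In view of Theorem \ref{thm:main}, one might hope that the counterexamples of \cite{Xu26,Bei26a} are special to $r=2$, and that Ramanujan $r$-coverings always exist once $r$ is large. This is false:

\begin{thm}\label{thm:lower}
For every even $r$ and every $\Delta\ge10^8r^4$ there is a connected simple graph of maximum degree $\Delta$, every $r$-covering of which has a new eigenvalue $\mu$ with $|\mu|\ge\rho+10^{-4}r^{-2}$.
\end{thm}

So for fixed even $r$, the smallest relative error valid for all simple graphs of maximum degree $\Delta$ lies between constant multiples of $\Delta^{-1/2}$ and $\Delta^{-1/60}$.

\subsection{Group labelings and loops}

Let $E(G)$ be the set of oriented edges, and $-e$ the reverse of $e$. We write $e\colon v\to x$ if $e$ goes from $v$ to $x$. Let $\Gamma$ be a finite group and $\pi$ a finite-dimensional complex representation of $\Gamma$. Following \cite{HPS18}, a \textbf{$\Gamma$-labeling} is a map $\gamma\colon E(G)\to\Gamma$ with $\gamma(-e)=\gamma(e)^{-1}$, and $A_{\gamma,\pi}$ is the block matrix whose $(v,x)$ block is $\sum_{e\colon v\to x}\pi(\gamma(e))$. A \textbf{pseudo-reflection} is a matrix $s$ of finite order with $\operatorname{rank}(s-I)=1$.

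\begin{thm}\label{thm:loops}
Suppose that $\pi(\Gamma)$ is generated by pseudo-reflections and fixes no non-zero vector. Then every connected graph, possibly with loops, has a $\Gamma$-labeling $\gamma$ such that all eigenvalues of $A_{\gamma,\pi}$ are at most $\rho$. In particular, every connected graph has a one-sided Ramanujan $r$-covering for every $r$.
\end{thm}

The last sentence is the case of the standard representation of $S_r$. The theorem is proved in \cite{HPS18} for loopless graphs and for regular graphs, and the general case is conjectured there in Question 6.6. The other part of that question, on the real roots of the $d$-matching polynomial, was settled by Amini \cite{Ami19}.

\subsubsection*{Some Remarks}

\begin{rem}
Theorem \ref{thm:main} allows an error at both ends of the spectrum, while Theorem \ref{thm:loops} is exact at one end. We do not obtain a single covering with both properties. The constant $C$ is large and the exponent $1/60$ is not optimized, so for $r=2$ and small $\Delta$ the bound of \cite{Bei26b} remains better.
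\end{rem}

\begin{rem}
The graphs in Theorem \ref{thm:lower} are irregular. We do not decide whether Ramanujan $r$-coverings always exist when $r$ is odd, or when $G$ is regular and $r\ge3$. See Section \ref{sec:open}.
\end{rem}

\subsection{Overview of the proof}

We work with determinants and make no use of interlacing families. To prove Theorem \ref{thm:loops}, we add a positive semidefinite potential to $\lambda-A_{\gamma,\pi}$ and maximize the logarithm of the determinant minus a price for the potential. The prices are read off the universal cover. At the maximum, the potential turns out to vanish.

\subsubsection*{Part (i): graphs of large degree}

Jadbabaie, Saberi and Sra \cite{JSS26} introduced the weight $\det(\lambda-A)\det(\lambda+A)$ on signings with $\|A\|<\lambda$, and inserted vertices one at a time, in a recursion reminiscent of \cite{HL72}. Their weight is also the starting point of \cite{Bei26a}, and it is ours. In \cite{JSS26} the two ends of the spectrum compete, at the cost of a factor $\sqrt2$.

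We divide the weight by the same expression at $\lambda+\eta$, for a tiny $\eta$. An insertion then multiplies the weight by a factor which is at most $1$ and is close to $1$ on average, so the two ends hardly interact. The induction controls the difference between the resolvents at $\lambda$ and at $\lambda+\eta$. The second resolvent is bounded, and is handled by concentration of measure. For general $r$, inserting a vertex is replaced by splitting a block in a partition of a fiber.

\subsubsection*{Part (ii): coverings with many sheets}

Here we maximize again, now over coverings of large girth and over weights on their half-edges. The determinants are those of the non-backtracking matrices in the Ihara--Bass formula \cite{Bas92}. Optimality in the weights shows that long walks contribute $O(\delta)$ to the inverse matrices, for a small parameter $\delta$. Optimality under switching two edges improves this to $O(\delta^2)$. That forces every weight to take its largest permitted value, which is the required spectral bound.

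\medskip

Section \ref{sec:background} collects preliminaries and reduces Theorem \ref{thm:main} to Theorems \ref{thm:degree} and \ref{thm:sheets}. Sections \ref{sec:loops}--\ref{sec:lower} prove Theorems \ref{thm:loops}, \ref{thm:degree}, \ref{thm:sheets} and \ref{thm:lower}, in this order, and can be read independently. Section \ref{sec:open} lists open questions.

\section{Background and Preliminary Claims}\label{sec:background}

\subsection{Coverings and the Universal Cover}

An $r$-covering is given by an $S_r$-labeling $\sigma$. Its vertex set is $V(G)\times[r]$, and for $e\colon v\to x$ the vertex $(v,i)$ is joined to $(x,\sigma_e(i))$. We also regard $\sigma_e$ as a map from functions on the fiber of $v$ to functions on the fiber of $x$. Let $A_\sigma$ be the adjacency matrix, and $\V$ the space of real functions with sum zero on every fiber. The new eigenvalues are the eigenvalues of $A_\sigma$ on $\V$.

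Let $T$ be the universal covering tree, let $\lambda>\rho$, and let $R=(\lambda-A_T)^{-1}$. For $e\colon v\to x$, choose an edge $\tilde v\tilde x$ of $T$ above $e$ and put
\[
g_v=R(\tilde v,\tilde v),\qquad \tau_e=R(\tilde v,\tilde x),\qquad y_e=\tau_e/\sqrt{g_vg_x}.
\]
These numbers do not depend on the choice, and $\tau_{-e}=\tau_e$. The identities below are classical, see \cite{Aom91}.

\begin{lem}\label{lem:tree}
We have $1/\lambda\le g_v\le1/(\lambda-\rho)$, $\tau_e>0$, and
\begin{equation}\label{eq:tree}
\lambda g_v=1+\sum_{e\colon v\to\cdot}\tau_e,\qquad \tau_e+\tau_e^2=g_vg_x,\qquad y_e^2=\frac{\tau_e}{1+\tau_e}.
\end{equation}
If $\lambda=\rho\cosh\theta$ with $0<\theta\le1$, then $y_e\le1-\theta^2/6$, and for every $v$ and $k\ge0$,
\begin{equation}\label{eq:decay}
\sum_{(e_1,\dots,e_k)}y_{e_1}^2\cdots y_{e_k}^2\le64\,\theta^{-4}\exp(-2k\theta),
\end{equation}
where the sum is over the non-backtracking walks of length $k$ from $v$.
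\end{lem}

\begin{proof}
The first bounds follow from $R=\sum_k\lambda^{-k-1}A_T^k$, and the first identity is a diagonal entry of $(\lambda-A_T)R=I$. Since $\tilde v\tilde x$ is a bridge, the Schur complement of $\lambda-A_T$ on $\{\tilde v,\tilde x\}$ has off-diagonal entry $-1$. It is the inverse of $\left(\begin{smallmatrix}g_v&\tau_e\\ \tau_e&g_x\end{smallmatrix}\right)$, which gives the other two identities. Next, $1/(1-y_e^2)=1+\tau_e\le\lambda/(\lambda-\rho)\le3/\theta^2$, so $y_e\le1-\theta^2/6$.

If $w$ lies on the path from $u$ to $u'$ in $T$, splitting walks at their first visit to $w$ gives $R(u,u')R(w,w)=R(u,w)R(w,u')$. Hence $R(u,u')=\sqrt{R(u,u)R(u',u')}\prod y_e\ge\lambda^{-1}\prod y_e$, the product being taken along the path. In terms of the Chebyshev polynomials $T_j$,
\[
R=\frac1{\rho\sinh\theta}\Bigl(I+2\sum_{j\ge1}\exp(-j\theta)\,T_j(A_T/\rho)\Bigr).
\]
The terms with $j<k$ vanish between vertices at distance $k$, and the sum of the others has norm at most $4\exp(-k\theta)/(\rho\theta^2)$. Since $\lambda\le2\rho$, this gives \eqref{eq:decay}.
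\end{proof}

\subsection{Linear Algebra and Concentration}

For a Hermitian matrix $X$ we write $X[f]=f^*Xf$. We freely use the Schur complement formulas for the determinant, the inverse and the inertia of a block matrix. If $Q$ is positive definite on a space $U$, and $Q'$ is its compression to a subspace, then $Q'^{-1}\preceq Q^{-1}$, where inverses are extended by zero. This follows from $Q^{-1}[f]=\max_{u\in U}(2\operatorname{Re}u^*f-Q[u])$.

\begin{lem}\label{lem:rank2}
Let $Q$ be Hermitian with inverse $R$, and let $Q'=Q+\xi\omega^*+\omega\xi^*$. Then
\[
\det Q'/\det Q=|1+\omega^*R\xi|^2-R[\xi]R[\omega].
\]
If this ratio is positive, then $Q$ and $Q'$ have the same inertia.
\end{lem}

\begin{proof}
The formula is the determinant lemma for a perturbation of rank two. The two forms agree on $\xi^\perp$, so their numbers of negative eigenvalues differ by at most one. The sign of the determinant gives the parity of this number.
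\end{proof}

\begin{fact}[{\cite[Theorem 6.7]{BLM13}}]\label{fact:conc}
Let $f$ be a function of finitely many independent random variables, and let $f_i$ be its infimum over the $i$-th variable. If $\sum_i(f-f_i)^2\le\nu$ always, then $\Pr(f>\E f+t)\le\exp(-t^2/2\nu)$ for all $t>0$.
\end{fact}

\subsection{Reduction of Theorem \ref{thm:main}}

Assume Theorems \ref{thm:degree} and \ref{thm:sheets}, and put $\ell=\log r$. Every eigenvalue of a covering is at most $\Delta\le\sqrt\Delta\,\rho$ in absolute value, so by enlarging $C$ we may assume that $\Delta+\ell$ is large. If $\Delta\ge\ell^{60}$, then $\Delta+\ell\le2\Delta$ and Theorem \ref{thm:degree} applies. Otherwise $\ell$ is large, and Theorem \ref{thm:sheets} applies with $\theta=\ell^{-1/2}$. Its error is $\cosh\theta-1\le1/\ell\le2(\Delta+\ell)^{-1/60}$. This proves Theorem \ref{thm:main}. Corollary \ref{cor:BL} is the case $r=2$, applied to each component. \qed

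\section{Potentials and the Proof of Theorem \ref{thm:loops}}\label{sec:loops}

We may assume that $\pi$ is unitary. Each pseudo-reflection in $\pi(\Gamma)$ has the form $I-(1-z_0)\xi\xi^*$, with $\xi$ a unit vector and $z_0\ne1$ a root of unity. Let $\Xi$ contain one such $\xi$ from each line that occurs. The group permutes these lines. They span the representation space, because their orthogonal complement is fixed by $\pi(\Gamma)$. Write $\xi_v$ for the copy of $\xi$ placed at the vertex $v$.

Fix $\lambda>\rho$. Given a labeling $\gamma$ and numbers $c_{v,\xi}\ge0$, put
\[
W_v=\sum_{\xi\in\Xi}c_{v,\xi}\,\xi\xi^*,\qquad Q=\lambda I+\bigoplus_vW_v-A_{\gamma,\pi}.
\]
Among all pairs $(\gamma,c)$ with $Q\succ0$, choose one which maximizes
\[
\log\det Q-\sum_{v,\xi}g_v\,c_{v,\xi}.
\]
Such pairs exist since $\Xi$ spans. The maximum is attained, since the objective tends to $-\infty$ when $c$ tends to infinity or $Q$ tends to a singular matrix. Let $R=Q^{-1}$. Differentiating in $c_{v,\xi}$ gives
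\begin{equation}\label{eq:kkt}
R[\xi_v]\le g_v,\qquad\text{with equality if }c_{v,\xi}>0 .
\end{equation}

Let $e\colon v\to x$ and $\xi\in\Xi$. Put $\omega=\pi(\gamma(e))^*\xi$ and $h_{e,\xi}=\omega_x^*R\,\xi_v$. For any power $z$ of $z_0$, we may multiply $\pi(\gamma(e))$ on the left by $I-(1-z)\xi\xi^*$ and change the label of $-e$ accordingly. This adds $(1-z)\xi_v\omega_x^*$ and its adjoint to $Q$, \emph{whether or not $e$ is a loop}. By Lemma \ref{lem:rank2} and maximality,
\[
|1+(1-z)h_{e,\xi}|^2-|1-z|^2R[\xi_v]R[\omega_x]\le1 .
\]
Averaging over $z$, whose mean is zero, and using \eqref{eq:kkt} and \eqref{eq:tree}, we get
\[
\operatorname{Re}h_{e,\xi}+|h_{e,\xi}|^2\le g_vg_x=\tau_e+\tau_e^2 .
\]
Hence $\operatorname{Re}h_{e,\xi}\le\tau_e$. The $(v,v)$ block of $QR=I$ now gives
\[
\operatorname{Re}\,\xi^*(\lambda I+W_v)R_{vv}\,\xi=1+\sum_{e\colon v\to\cdot}\operatorname{Re}h_{e,\xi}\le\lambda g_v .
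\]
Multiply by $c_{v,\xi}$ and sum over $\xi$. By \eqref{eq:kkt}, $\tr(W_vR_{vv})=g_v\sum_\xi c_{v,\xi}$, so what remains is $\tr(W_vR_{vv}W_v)\le0$. As $R_{vv}\succ0$, we conclude that $W_v=0$ for all $v$, and so $A_{\gamma,\pi}\prec\lambda I$. There are finitely many labelings, and the theorem follows on letting $\lambda$ decrease to $\rho$. \qed

\section{Large Degree and the Proof of Theorem \ref{thm:degree}}\label{sec:degree}

In this section $G$ is simple, $\eps=\Delta^{-1/60}$ and $r\le\exp(1/\eps)$. We assume throughout that $\eps$ is smaller than a suitable absolute constant. Put
\[
\lambda=1+4\eps,\qquad\eta=\eps^8,\qquad p=\lceil\eps^{-2}\rceil,\qquad\alpha=\rho^{-2}\le\Delta^{-1}=\eps^{60},\qquad A=\sqrt\alpha\,A_\sigma .
\]
We seek $\sigma$ such that $A$ has norm less than $\lambda$ on $\V$. The universal cover enters only through the following lemma.

\begin{lem}\label{lem:numbers}
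There are numbers $m_v\ge1/2$ and $0\le\beta_v\le\eps^5$ such that for every vertex $v$,
\[
\frac1{m_v}+\alpha\sum_{x\sim v}m_x=1+3\eps,\qquad m_v^2\Bigl(\eps^7+\alpha\sum_{x\sim v}\beta_x\Bigr)\le\beta_v .
\]
\end{lem}

\begin{proof}
Apply Lemma \ref{lem:tree} at the point $(1+\eps)\rho$, and put $\hat g_v=\rho g_v\le1/\eps$. Then $\alpha\hat g_v\hat g_x=\tau_e(1+\tau_e)\le\tau_e(1+\alpha/\eps^2)$, so
\[
\frac1{\hat g_v}+\alpha\sum_{x\sim v}\hat g_x\le(1+\alpha/\eps^2)(1+\eps)\le1+2\eps .
\]
The increasing map $m\mapsto\bigl((1+3\eps-\alpha\sum_{x\sim v}m_x)^{-1}\bigr)_v$ therefore preserves the box $0\le m\le\hat g$. Let $m$ be a fixed point. Then $m_v\ge1/2$, and subtracting the two relations gives
\[
\hat g_v-m_v\ge m_v\hat g_v\Bigl(\eps+\alpha\sum_{x\sim v}(\hat g_x-m_x)\Bigr).
\]
Take $\beta=\eps^6(\hat g-m)$.
\end{proof}

\subsection{Flats and Weights}

A \textbf{root} at $v$ is a vector $(\one_{(v,i)}-\one_{(v,j)})/\sqrt2$ with $i\ne j$. Choose a partition of each fiber into blocks. The functions in $\V$ which are constant on blocks form a subspace $U$, called a \textbf{flat}. If $D_1,D_2$ are distinct blocks in the fiber of $v$, the unit vector $\xi$ in the direction of $\one_{D_1}/|D_1|-\one_{D_2}/|D_2|$ is a \textbf{normal} of $U$ at $v$. Then $U'=U\cap\xi^\perp$ is the flat obtained by merging the two blocks into $D=D_1\cup D_2$.

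Every non-zero flat has a normal. The projection to $U$ of a root at $v$ is either zero or a multiple of a normal at $v$. So if $X\succeq0$ is supported on $U$, a non-negative upper bound on $X[\xi]$ for all normals at $v$ holds for all roots at $v$ as well.

Let $A_U$ be the compression of $A$ to $U$. When $\|A_U\|<\lambda$ and $t\ge\lambda$, define
\[
R_U^\pm(t)=(t\mp A_U)^{-1},\qquad B_U^\pm=R_U^\pm(\lambda)-R_U^\pm(\lambda+\eta)\succeq0,
\]
both extended by zero, and
\[
w_U(\sigma)=\prod_\pm\left(\frac{\det(\lambda\mp A_U)}{\det(\lambda+\eta\mp A_U)}\right)^p .
\]
When $\|A_U\|\ge\lambda$, put $w_U(\sigma)=0$. For $U=0$ the weight is $1$. Let $Z_U=\sum_\sigma w_U(\sigma)$. If $Z_U>0$, let $\Pr_U$ and $\E_U$ refer to the probability measure $w_U/Z_U$. Our goal is $Z_\V>0$.

Fix a normal $\xi$ of $U$ at $v$, and let $c$ be the projection of $A\xi$ to $U'$. When $w_{U'}>0$, put
\[
a^\pm=\lambda+\eta-R_{U'}^\pm(\lambda+\eta)[c],\qquad b^\pm=\eta+B_{U'}^\pm[c]\ge\eta .
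\]
Then $a^\pm-b^\pm=\lambda-R_{U'}^\pm(\lambda)[c]$. There are no loops, so $A[\xi]=0$. By Schur complements, $w_U>0$ if and only if $w_{U'}>0$ and $a^\pm>b^\pm$ for both signs. In that case
\begin{equation}\label{eq:schur}
w_U=w_{U'}\prod_\pm\Bigl(1-\frac{b^\pm}{a^\pm}\Bigr)^p,\qquad R_U^\pm(t)[\xi]=\frac1{t-R_{U'}^\pm(t)[c]} .
\end{equation}
In particular $w_U\le w_{U'}$ always, and whenever $w_U>0$,
\begin{equation}\label{eq:cancel}
w_U\,B_U^\pm[\xi]\le w_{U'}\frac{b^\pm}{(a^\pm)^2}\le\frac{w_{U'}}\eta,\qquad w_U\,\bigl(R_U^\pm(\lambda)[\xi]\bigr)^p\le\frac{w_{U'}}{\eta^p}.
\end{equation}

\begin{lem}\label{lem:sample}
Suppose that $Z_{U'}>0$, and fix a sign. Then
\begin{equation}\label{eq:mean}
\E_{U'}B_{U'}^\pm[c]=\alpha\sum_{e\colon v\to\cdot}\ \avg_\zeta\ \E_{U'}B_{U'}^\pm[\sigma_e\zeta],
\end{equation}
where $\zeta$ runs over the roots supported on $D$. Moreover, for each $t\ge\lambda+\eta$, the inequality
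\begin{equation}\label{eq:lucky}
R_{U'}^\pm(t)[c]\le\frac\eps2+\alpha\sum_{x\sim v}\ \max_{\zeta\text{ a root at }x}R_{U'}^\pm(t)[\zeta]
\end{equation}
fails with $\Pr_{U'}$-probability at most $\exp(-\eps^{-40})$.
\end{lem}

\begin{proof}
Condition on the labels of the edges not incident with $v$, and on the cosets $\sigma_e\Sym(D)$ for the edges $e$ leaving $v$. Functions in $U'$ are constant on $D$, so these data determine $A_{U'}$ and $w_{U'}$. Hence the $\sigma_e$ are conditionally independent and uniform in their cosets.

The unit vectors $z_e=\sigma_e\xi$ are then independent, have mean zero, and lie on distinct fibers. The group $\Sym(D)$ acts irreducibly on the vectors supported on $D$ with sum zero, so the covariance of $z_e$ is $\avg_\zeta(\sigma_e\zeta)(\sigma_e\zeta)^*$. Since $c$ is the projection of $\sqrt\alpha\sum_ez_e$, this proves \eqref{eq:mean}.

Now let $X=R_{U'}^\pm(t)$, so that $\|X\|\le1/\eta$, and let $f=X[c]^{1/2}$. In the same way, the conditional mean $\mu$ of $f^2$ is at most the last term of \eqref{eq:lucky}, and $\mu\le1/\eta$. At any point we can write $f=\ip u{\sqrt\alpha\sum z_e}$, where $u$ is $X^{1/2}$ applied to a unit vector, so $|u|^2\le1/\eta$. Changing $z_e$ alone decreases $f$ by at most $2\sqrt\alpha$ times the norm of $u$ on the fiber containing $z_e$. So Fact \ref{fact:conc} applies with $\nu=4\alpha/\eta$. As $\E f\le\sqrt\mu$ and $(\sqrt{\mu+\eps/2}-\sqrt\mu)^2\ge\eps^2\eta/32$, the failure probability is at most $\exp(-\eps^2\eta^2/256\alpha)\le\exp(-\eps^{-40})$.
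\end{proof}

\subsection{Good Flats}

\begin{defn}
A flat $U$ is \textbf{good} if $Z_U>0$ and, for every vertex $v$, every normal $\xi$ of $U$ at $v$ and both signs,
\[
Z_U\ge Z_{U'}/2\qquad\text{and}\qquad\E_UB_U^\pm[\xi]\le\beta_v .
\]
\end{defn}

For a good flat, $\Pr_U\le2\Pr_{U'}$. We first use this to bound the resolvents at $\lambda+\eta$.

\begin{lem}\label{lem:local}
Let $U$ be good and $v$ a vertex. With $\Pr_U$-probability at least $1-\exp(-\eps^{-30})$, we have $R_U^\pm(\lambda+\eta)[\zeta]\le m_v$ for both signs and all roots $\zeta$ at $v$.
\end{lem}

\begin{proof}
Let $n=\lceil8/(\eps\eta)\rceil$ and $t_j=\lambda+\eta+j\eps\eta/4$ for $0\le j\le n$. Consider \eqref{eq:lucky} for both signs, all $t_j$, and all normals of $U$ at vertices within distance $n$ of $v$. These are at most $2(n+1)r^2\Delta^{n+1}\le\exp(\eps^{-10})$ inequalities, and each fails with $\Pr_U$-probability at most $2\exp(-\eps^{-40})$. So we may assume that all of them hold.

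We show by downward induction on $j$ that $R_U^\pm(t_j)[\zeta]\le m_u$ for all roots $\zeta$ at vertices $u$ within distance $j$ of $v$. For $j=n$ this holds because $\|R_U^\pm(t_n)\|\le1/2$. For $j<n$, let $\xi$ be a normal at such a vertex $u$. We have
\[
R_{U'}^\pm(t_j)\preceq R_U^\pm(t_j)\preceq(1+\eps/4)R_U^\pm(t_{j+1}).
\]
Since $\alpha\sum_{x\sim u}m_x\le2$, the induction hypothesis and \eqref{eq:lucky} give $R_{U'}^\pm(t_j)[c]\le\eps+\alpha\sum_{x\sim u}m_x$. By \eqref{eq:schur} and Lemma \ref{lem:numbers}, $R_U^\pm(t_j)[\xi]\le m_u$.
\end{proof}

The root $\sigma_e\zeta$ in \eqref{eq:mean} is random, and is correlated with the matrix evaluated at it. The next lemma shows that this does little harm. It is the only reason for taking $p>1$, and it is trivial when $r=2$.

\begin{lem}\label{lem:decouple}
Let $U$ be good, $e\colon v\to x$, and $\zeta$ a root at $v$. Then $\E_UB_U^\pm[\sigma_e\zeta]\le\beta_x+\eps^8$.
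\end{lem}

\begin{proof}
Let $Y$ be the maximum of $R_U^\pm(\lambda)[\,\cdot\,]$ over both signs and all roots at $v$ or $x$, and let $M=3/\eta$. By \eqref{eq:cancel} and goodness, $\E_UY^p\le4r^2\eta^{-p}$. Therefore
\begin{equation}\label{eq:tail}
\E_U\bigl[Y\one_{Y>M}\bigr]\le4r^2M\,3^{-p}\le\eps^9 .
\end{equation}

Let $\zeta'$ be any root at $v$. Choose a product $\phi$ of at most two transpositions with $\phi\zeta'=\zeta$. Replacing $\sigma_e$ by $\sigma_e\phi$ is a bijection $\sigma\mapsto\sigma'$ of the set of labelings, and $\sigma'_e\zeta'=\sigma_e\zeta$. It changes $A$ by at most two terms of the form $-2\sqrt\alpha(\zeta_1\zeta_2^*+\zeta_2\zeta_1^*)$, with $\zeta_1$ a root at $v$ and $\zeta_2$ a root at $x$.

Suppose that $w_U(\sigma)>0$ and $Y(\sigma)\le M$. Let $Q$ be one of the four matrices $\lambda\mp A_U$, $\lambda+\eta\mp A_U$, and let $Q'$ be its counterpart for $\sigma'$. Then $Q'-Q$ has rank at most $4$, and
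\[
\|Q^{-1/2}(Q'-Q)Q^{-1/2}\|\le\kappa:=8M\sqrt\alpha\le24\eps^{22}.
\]
It follows that $w_U(\sigma')\ge(1-16p\kappa)w_U(\sigma)$. It also follows that the value of $B_U^\pm$ at a root at $x$, which is at most $M$, decreases by at most $3\kappa M$. As $19p\kappa M\le\eps^9$,
\[
w_U(\sigma)\,B_U^\pm(\sigma)[\sigma_e\zeta]\le w_U(\sigma')\,B_U^\pm(\sigma')[\sigma'_e\zeta']+\eps^9w_U(\sigma).
\]
Summing over these $\sigma$, and using \eqref{eq:tail} for the others, gives $\E_UB_U^\pm[\sigma_e\zeta]\le\E_UB_U^\pm[\sigma_e\zeta']+2\eps^9$. Now average over $\zeta'$. For each $\sigma$, the vector $\sigma_e\zeta'$ runs over all roots at $x$, and for each fixed root the expectation is at most $\beta_x$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:degree}}

We show that every flat $U$ is good, by induction on its dimension. This is clear for $U=0$. Otherwise let $\xi$ be a normal of $U$ at $v$, so that $U'$ is good. By \eqref{eq:mean}, Lemma \ref{lem:decouple} applied to $U'$, and Lemma \ref{lem:numbers},
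\begin{equation}\label{eq:b}
\E_{U'}b^\pm\le2\eps^8+\alpha\sum_{x\sim v}\beta_x\le\frac{\beta_v}{m_v^2}-\frac{\eps^7}2 .
\end{equation}
Apply Lemma \ref{lem:local} to $U'$ at each neighbor of $v$, and use \eqref{eq:lucky} with $t=\lambda+\eta$. Outside an event of $\Pr_{U'}$-probability at most $\eps^{20}$, we obtain
\[
a^\pm\ge\lambda-\frac\eps2-\alpha\sum_{x\sim v}m_x\ge\frac1{m_v}\qquad\text{for both signs.}
\]
When this holds, \eqref{eq:schur} gives $w_U/w_{U'}\ge1-pm_v(b^++b^-)$. This is true also if $w_U=0$, as the right side is then not positive. Hence
\[
Z_U/Z_{U'}\ge1-\eps^{20}-2p\beta_v/m_v\ge1-9\eps^3\ge1/2 .
\]
Finally, by \eqref{eq:cancel} and \eqref{eq:b},
\[
\frac{Z_U}{Z_{U'}}\,\E_UB_U^\pm[\xi]\le m_v^2\,\E_{U'}b^\pm+\frac{\eps^{20}}\eta\le\beta_v-\frac{\eps^7}8+\eps^{12}\le(1-9\eps^3)\beta_v,
\]
where the last step uses $\beta_v\le\eps^5$. So $U$ is good. In particular $Z_\V>0$, which proves the theorem. \qed

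\section{Many Sheets and the Proof of Theorem \ref{thm:sheets}}\label{sec:sheets}

Let $\lambda=\rho\cosh\theta$, and let $g_v,\tau_e,y_e$ be as in Lemma \ref{lem:tree}. In this section $X\lesssim Y$ means that $X\le(\Delta/\theta)^{C}Y$ for an absolute constant $C$, and $O^*(Y)$ denotes a number or vector whose norm is $\lesssim Y$. Put
\[
\delta=(\theta/\Delta)^{C_1},\qquad L=\lceil2\theta^{-1}\log(1/\delta)\rceil,\qquad\kappa=\theta^2/6 .
\]
Here $C_1$ is a large absolute constant, on which the exponents implicit in $\lesssim$ will not depend. By the hypothesis of the theorem we may assume that $r\ge\Delta^{20L}$. Note that $\Delta^{-3L}\le\exp(-2L\theta)\le\delta^4$.

\subsection{Switchings}

Call two edges of a covering \textbf{far} if each endpoint of one is at distance more than $2L$ from each endpoint of the other. Among the $r$ edges above a given edge of $G$, all but at most $4\Delta^{2L+1}\le\delta^4r$ are far from any given one. A \textbf{switching} exchanges the heads of two far edges above the same $e\in E(G)$, and produces another $r$-covering. The following argument goes back to \cite{ES63}.

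\begin{lem}\label{lem:girth}
There is an $r$-covering of girth greater than $2L$, and switchings preserve this property.
\end{lem}

\begin{proof}
Suppose that the girth before a switching is $\ell$, and consider a cycle through a new edge. Either it contains an old path between the two far edges, and is longer than $2L$, or it is formed from two old cycles, one through each removed edge, and has length at least $2\ell$. This proves the second claim. For the first, take a covering of maximal girth with as few shortest cycles as possible. If its girth were at most $2L$, switching an edge of a shortest cycle would contradict this choice.
\end{proof}

\subsection{An Extremal Covering}

A \textbf{half-edge} is a pair $h=(e,i)\in E(G)\times[r]$. If $e\colon v\to x$, it is attached to the vertex $(v,i)$, and we put $y_h=y_e$. The set $\{e\}\times[r]$ is the \textbf{fiber} of $e$. Write $k\sim h$ if $k\ne h$ and both are attached to the same vertex. A covering pairs $h$ with $\bar h=(-e,\sigma_e(i))$.

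On real functions of half-edges, let $J$ be the permutation matrix of this pairing, and $P$ the orthogonal projection onto the functions with sum zero on every fiber. They commute. On the range of $P$, the matrix $J$ has eigenvalues $1$ and $-1$ with the same multiplicity $n_0$. Given weights $0<s_h\le\sqrt{y_h}$, let $N_{hk}=s_hs_k$ if $k\sim h$, and $N_{hk}=0$ otherwise. On the range of $P$, define
\[
M^\pm=P(\pm J-N)P .
\]
Since $N\succeq-\operatorname{diag}(s_h^2)\succeq-(1-\kappa)I$, the $n_0$ smallest eigenvalues of $M^\pm$ are at most $-\kappa$. Call $(\sigma,s)$ \textbf{admissible} if $\sigma$ has girth greater than $2L$ and, for both signs, the other $n_0$ eigenvalues are positive. Then $R^\pm=(M^\pm)^{-1}$, extended by zero, satisfies
\begin{equation}\label{eq:lowerR}
R^\pm+\kappa^{-1}P\succeq0 .
\end{equation}

\begin{lem}\label{lem:ihara}
If $(\sigma,s)$ is admissible and $s_h^2=y_h$ for all $h$, then the new eigenvalues of $\sigma$ lie in $(-\lambda,\lambda)$.
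\end{lem}

\begin{proof}
Let $\Sigma=\operatorname{diag}(y_h)$, and let $(Sf)(h)$ be $s_h$ times the value of $f$ at the vertex of $h$. Then $N=SS^*-\Sigma$. The weights are constant on fibers, so $\Sigma$ commutes with $P$, and $S$ and $S^*$ map $\V$ and the range of $P$ into each other. On the direct sum of these two spaces, the two Schur complements of $\left(\begin{smallmatrix}\pm J+\Sigma&S\\S^*&I\end{smallmatrix}\right)$ are $M^\pm$ and
\[
Q^\pm=I-S^*(\pm J+\Sigma)^{-1}S .
\]
As $M^\pm$ and $\pm J+\Sigma$ have the same inertia, $Q^\pm\succ0$ on $\V$. An edge above $e\colon v\to x$ contributes $y_e^2/(1-y_e^2)=\tau_e$ to each of its two diagonal entries of $Q^\pm$, and $\mp y_e/(1-y_e^2)=\mp\sqrt{g_vg_x}$ to its off-diagonal entries. By \eqref{eq:tree}, $Q^\pm=g^{1/2}(\lambda\mp A_\sigma)g^{1/2}$, where $g$ multiplies the fiber of $v$ by $g_v$. So $\lambda\mp A_\sigma\succ0$ on $\V$.
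\end{proof}

Admissible pairs exist, by Lemma \ref{lem:girth} with small weights. From now on, fix one which maximizes
\[
\Phi(\sigma,s)=\log|\det M^+|+\log|\det M^-|+2\delta\sum_h\log s_h .
\]
The maximum is attained, because $\Phi\to-\infty$ when a weight or an eigenvalue tends to zero. We will show that $s_h^2=y_h$ for all $h$.

\subsection{The Contribution of Long Walks}

We begin by showing that the entries of $R^\pm$ which concern us are, up to a small error, those of $\pm J$ plus a Gram matrix.

\begin{lem}\label{lem:gram}
For each sign there are vectors $\psi_h^\pm$ in a Euclidean space, with sum zero over every fiber, that have the following properties.
\begin{enumerate}
\item If $k=\bar h$, or if the vertices of $h$ and $k$ are equal or at distance more than $2L$, then
\[
R^\pm_{hk}=\pm J_{hk}+\ip{\psi_h^\pm}{\psi_k^\pm}+O^*(\delta^4).
\]
\item Let $\chi_h^\pm=\sum_kN_{hk}\psi_k^\pm$, and let $\bar\chi_e^\pm$ be its average over the fiber of $e$. For $h$ in this fiber,
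\[
\pm\psi_{\bar h}^\pm=\chi_h^\pm-\bar\chi_e^\pm+O^*(\delta^2).
\]
\end{enumerate}
\end{lem}

\begin{proof}
Fix the sign and omit it. Put $\hat J=\pm JP$, $\hat N=PNP$ and $\Theta=(\hat N\hat J)^L$. From $M=\hat J-\hat N$ we get $R\hat N\hat J=R-\hat J=\hat J\hat NR$. Hence $R\Theta=\Theta^*R$, and
\begin{equation}\label{eq:expand}
R=\sum_{j<2L}\hat J(\hat N\hat J)^j+\Theta^*R\,\Theta .
\end{equation}
Using \eqref{eq:lowerR}, define $\psi(f)=(R+\kappa^{-1}P)^{1/2}\Theta f$ and $\psi_h=\psi(\one_h)$. Since $\Theta=\Theta P$, these vectors sum to zero over every fiber.

The matrix $N$ has norm at most $\Delta$ on both $\ell^1$ and $\ell^2$, and $\|(I-P)f\|_2\le\|f\|_1/\sqrt r$. So deleting the projections from $\hat J(\hat N\hat J)^j\one_h$ or $(\hat N\hat J)^j\one_h$, one at a time from the right, changes the vector by at most $(j+1)\Delta^j/\sqrt r$. The sum of these errors over $j<2L$ is $\lesssim\delta^4$.

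The vector $(NJ)^L\one_h$ is a sum over the non-backtracking walks $k_1,\dots,k_L$ that continue the edge of $h$. By the girth condition, distinct walks contribute to distinct coordinates. The coefficient of a walk is at most $y_{k_1}\cdots y_{k_{L-1}}$. By \eqref{eq:decay},
\begin{equation}\label{eq:theta}
|\Theta\one_h|^2\lesssim\delta^4 .
\end{equation}

The $(k,h)$ entry of $J(NJ)^j$ vanishes unless some non-backtracking walk with $j+1$ edges leaves through $h$ and arrives through $k$. For the pairs in (1) and $1\le j<2L$, the girth or the distance rules this out. So (1) follows from \eqref{eq:expand} and \eqref{eq:theta}.

For (2), note that $\psi(M\one_h)=\pm\psi_{\bar h}-\chi_h+\bar\chi_e$, and that
\[
|\psi(M\one_h)|^2=\ip{\Theta M\one_h}{R\Theta M\one_h}+\kappa^{-1}|\Theta M\one_h|^2 .
\]
We have $\Theta M=(P-\hat N\hat J)\Theta\hat J$ and $R\Theta M=\Theta^*=\hat J\Theta\hat J$, while $\Theta\hat J\one_h=\pm\Theta\one_{\bar h}$. By \eqref{eq:theta}, the right side is $\lesssim\delta^4$.
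\end{proof}

We now treat the two signs together. In the direct sum of the two spaces, put
\[
\psi_h=(\psi_h^+,\psi_h^-),\qquad\chi_h=(\chi_h^+,\chi_h^-),\qquad\varphi_h=(\psi_{\bar h}^+,-\psi_{\bar h}^-),\qquad u_h=\ip{\psi_h}{\varphi_h}.
\]
Then $|\varphi_h|=|\psi_{\bar h}|$ and $u_h=u_{\bar h}$. Write $\avg_e$ for the average over the fiber of $e$, and define $X\ge Y\ge\delta$ and $u^*,\bar u^*\ge0$ by
\begin{align*}
X^2&=\max\bigl(\delta^2,\ \max_h|\psi_h|^2\bigr),&u^*&=\max\bigl(0,\ \max_hu_h\bigr),\\
Y^2&=\max\bigl(\delta^2,\ \max_e\avg_e|\psi_h|^2\bigr),&\bar u^*&=\max\bigl(0,\ \max_e\avg_eu_h\bigr).
\end{align*}
We have $|\chi_h|\le\Delta X$ and $\avg_e|\chi_h|^2\le\Delta^2Y^2$. So Lemma \ref{lem:gram}(2) gives
\begin{equation}\label{eq:point}
|\varphi_h|^2=|\chi_h|^2+O^*(XY),\qquad u_h=\ip{\psi_h}{\chi_h}+O^*(XY).
\end{equation}
Subtracting the mean does not increase $\avg_e|\chi_h|^2$, and $\avg_e\psi_h=0$. So the averaged versions have smaller errors:
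\begin{equation}\label{eq:avg}
\avg_e|\varphi_h|^2\le\avg_e|\chi_h|^2+O^*(\delta^2Y),\qquad\avg_eu_h=\avg_e\ip{\psi_h}{\chi_h}+O^*(\delta^2Y).
\end{equation}

\begin{lem}\label{lem:stable}
We have $Y^2\lesssim\bar u^*+\delta^2$ and $X^2\lesssim u^*+Y^2$.
\end{lem}

\begin{proof}
Expanding the square gives the identity
\[
\frac{|\chi_h|^2}{s_h^2}=\Bigl|\sum_{k\sim h}s_k\psi_k\Bigr|^2=\sum_{k\sim h}\bigl(s_k^2|\psi_k|^2+\ip{\psi_k}{\chi_k}\bigr)-\ip{\psi_h}{\chi_h}.
\]
Since $s_k^2\le y_k$ for all $k$,
\begin{equation}\label{eq:vertex}
|\chi_h|^2+y_h\ip{\psi_h}{\chi_h}\le y_h\sum_{k\sim h}\bigl(y_k|\psi_k|^2+\ip{\psi_k}{\chi_k}\bigr).
\end{equation}
Put $F_h=|\psi_h|^2+y_hu_h$. By \eqref{eq:point} and \eqref{eq:vertex},
\[
F_{\bar h}\le y_h\sum_{k\sim h}\bigl(y_kF_k+(1-y_k^2)u_k\bigr)+O^*(XY).
\]
Consider the non-negative matrix $\mathcal L$ given by $(\mathcal LF)_{\bar h}=y_h\sum_{k\sim h}y_kF_k$. By \eqref{eq:decay}, the row sums of $\mathcal L^j$ are $\lesssim\exp(-2j\theta)$. Iterating the last inequality therefore gives $\max_hF_h\lesssim u^*+XY$. On the other hand, by Cauchy--Schwarz,
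\[
F_h+F_{\bar h}\ge(1-y_h)\bigl(|\psi_h|^2+|\psi_{\bar h}|^2\bigr)\ge\kappa|\psi_h|^2 .
\]
Hence $X^2\lesssim u^*+XY$, which gives the second claim.

The coefficients in \eqref{eq:vertex} are constant on fibers. So we may average it over a fiber, and repeat the argument for the fiber averages of $F$, with \eqref{eq:avg} in place of \eqref{eq:point}. This gives $Y^2\lesssim\bar u^*+\delta^2Y+\delta^2$, and the first claim follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm:sheets}}

First we vary the weights. We have $s_h\,\partial\Phi/\partial s_h=2\delta-2\sum_\pm(NR^\pm)_{hh}$. This is non-negative, and it vanishes if $s_h^2<y_h$. By Lemma \ref{lem:gram}(1),
\begin{equation}\label{eq:stationary}
\ip{\psi_h}{\chi_h}\le\delta+O^*(\delta^4),\qquad\text{with equality if }s_h^2<y_h .
\end{equation}
By \eqref{eq:avg}, $\bar u^*\lesssim\delta+\delta^2Y$, so Lemma \ref{lem:stable} gives $Y^2\lesssim\delta$. By \eqref{eq:point}, $u^*\lesssim\delta+XY$, so the same lemma gives
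\begin{equation}\label{eq:apriori}
X^2\lesssim\delta .
\end{equation}

Next we vary the covering. Let $h,k$ lie in the fiber of $e$ and belong to far edges. Switch these edges and keep the weights. This replaces $J$ by $J-\xi\omega^*-\omega\xi^*$, where $\xi=\one_h-\one_k$ and $\omega=\one_{\bar h}-\one_{\bar k}$ lie in the range of $P$. We have $\omega^*J\xi=2$ and $J[\xi]=J[\omega]=0$. By Lemma \ref{lem:rank2}, Lemma \ref{lem:gram}(1) and \eqref{eq:apriori}, $\det M^\pm$ is multiplied by
\[
(1\mp\omega^*R^\pm\xi)^2-R^\pm[\xi]R^\pm[\omega]=1\pm2\ip{\psi_h^\pm-\psi_k^\pm}{\psi_{\bar h}^\pm-\psi_{\bar k}^\pm}+O^*(\delta^2).
\]
Both factors are $1+O^*(\delta)$, so they are positive if $C_1$ is large. By Lemmas \ref{lem:rank2} and \ref{lem:girth}, the new pair is admissible. By maximality the product of the two factors is at most $1$, so
\[
\ip{\psi_h-\psi_k}{\varphi_h-\varphi_k}\lesssim\delta^2 .
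\]
For the remaining $k$ in the fiber, whose proportion is at most $\delta^4$, the left side is at most $4X^2\lesssim\delta$. Both $\psi_k$ and $\varphi_k$ sum to zero over the fiber. So averaging over $k$ gives
\begin{equation}\label{eq:switch}
u_h+\avg_eu_k\lesssim\delta^2\qquad\text{for every $h$ in the fiber of $e$.}
\end{equation}

Averaging \eqref{eq:switch} over $h$ gives $\bar u^*\lesssim\delta^2$, and hence $Y^2\lesssim\delta^2$ by Lemma \ref{lem:stable}. As $|\avg_eu_k|\le Y^2$, \eqref{eq:switch} now gives $u^*\lesssim\delta^2$, and hence $X^2\lesssim\delta^2$. Thus $\ip{\psi_h}{\chi_h}=O^*(\delta^2)$ for all $h$. If $C_1$ is large, this excludes equality in \eqref{eq:stationary}. So $s_h^2=y_h$ for all $h$, and Lemma \ref{lem:ihara} completes the proof. \qed

\section{Graphs Without Ramanujan Coverings and the Proof of Theorem \ref{thm:lower}}\label{sec:lower}

As in \cite{Xu26,Bei26a}, we hang triangles on a tree. The obstruction for general even $r$ is that a permutation of $[r]$ has either several cycles or a cycle of even length. We attach many leaves to the triangles, so that they interact only weakly. Put
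\[
D=\Delta-3,\qquad\lambda_0=1+\sqrt{D+1},\qquad a=\frac1{48r},\qquad N=\lfloor a\lambda_0\rfloor .
\]
Then $\lambda_0\ge\sqrt\Delta\ge2/a^2$ and $N\ge a\lambda_0/2$. To build $G$, take $N$ disjoint triangles, attach $D$ leaves to each of their vertices, and join a new vertex, the \textbf{center}, to one vertex of each triangle. The maximum degree is $\Delta$.

The function $\phi(\lambda)=\lambda-D/\lambda-2$ vanishes at $\lambda_0$, and $1\le\phi'\le2$ on $[\lambda_0,\infty)$. Define $\lambda_2,\lambda_3>\lambda_0$ by $\phi(\lambda_2)=2a^2$ and $\phi(\lambda_3)=3a^2$. Then $\lambda_3\le4\lambda_0/3$ and $\lambda_3-\lambda_2\ge a^2/2\ge10^{-4}r^{-2}$. It suffices to show that $\rho\le\lambda_2$, and that every $r$-covering has a new eigenvalue of absolute value at least $\lambda_3$.

Consider any covering of $G$, finite or not, with adjacency operator $A$. Let $f$ be a function on the vertices above the triangles, and let $A_0$ be the adjacency operator of the subgraph they induce. For $\lambda>0$, the minimum of the form $\lambda\mp A$ over all extensions of $f$ is
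\[
q_\lambda^\pm(f)=(\phi(\lambda)+2)\|f\|^2\mp A_0[f]-\frac1\lambda\sum_o\Bigl(\sum_{u\sim o}f(u)\Bigr)^2,
\]
where $o$ runs over the vertices above the center.

\subsection{The Universal Cover}

Here the triangles lift to disjoint two-way infinite paths. Root the tree on one of them. Each vertex $o$ then has one parent and $N-1$ children, and each path contains at most one child of a vertex above the center. Bound $(\sum_{u\sim o}f(u))^2$ by twice the square of the value at the parent, plus $2N$ times the sum of the squares at the children. Writing $f_\ell$ for the restriction of $f$ to the path $\ell$, we get
\[
\sum_o\Bigl(\sum_{u\sim o}f(u)\Bigr)^2\le2\|f\|^2+2N\sum_\ell\max f_\ell^2 .
\]
On a path, $A_0[f_\ell]=2\|f_\ell\|^2-\|\nabla f_\ell\|^2$ and $\max f_\ell^2\le\|f_\ell\|\,\|\nabla f_\ell\|$, where $\nabla$ is the difference operator. Completing the square gives
\[
q_\lambda^+(f)\ge\Bigl(\phi(\lambda)-\frac2\lambda-\frac{N^2}{\lambda^2}\Bigr)\|f\|^2 .
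\]
This is non-negative at $\lambda=\lambda_2$. The spectrum of a tree is symmetric, so $\rho\le\lambda_2$.

\subsection{The Finite Coverings}

After relabeling fibers, we may assume that the edges at the center carry the identity permutation. Above the $j$-th triangle lies a union of cycles. If there are at least two, some non-zero function which is constant on each cycle has sum zero on every fiber, and it has $A_0$-eigenvalue $2$. If there is only one, its length $3r$ is even. The alternating function then has eigenvalue $-2$, and it has sum zero on every fiber because $r$ is even.

In either case, scale the function to $f_j$ with norm $1$ on each of its three fibers. Let $x_j\in\mathbb R^r$ be its restriction to the fiber adjacent to the center. At least $N/2$ of the $f_j$ have the same eigenvalue $\pm2$, and we keep only these. The Gram matrix of their unit vectors $x_j$ has trace at least $N/2$ and rank less than $r$. So there are coefficients with $\sum t_j^2=1$ and $|\sum t_jx_j|^2\ge N/2r$. For $f=\sum t_jf_j$ and the corresponding sign,
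\[
q_{\lambda_3}^\pm(f)\le3\phi(\lambda_3)-\frac N{2r\lambda_3}\le9a^2-\frac{3a}{16r}=0 .
\]
The minimizing extension of $f$ lies in $\V$. So $\lambda_3\mp A$ is not positive definite on $\V$, as required. \qed

\section{Open Questions}\label{sec:open}

The results above leave the following questions unanswered.

\begin{ques}
\textbf{Odd number of sheets:} Is there an odd $r\ge3$ such that every graph has a Ramanujan $r$-covering? The construction of Section \ref{sec:lower} fails for odd $r$, since the standard representation of an $r$-cycle then has neither $1$ nor $-1$ as an eigenvalue.
\end{ques}

\begin{ques}
\textbf{Regular graphs:} Given $d$, does every $d$-regular graph have a Ramanujan $r$-covering once $r$ is large enough in terms of $d$?
\end{ques}

\begin{ques}
\textbf{The size of the error:} Is there an absolute constant $C$ such that every simple graph has, for every $r$, an $r$-covering whose new eigenvalues lie in $[-\rho-C,\rho+C]$? By Theorem \ref{thm:lower}, an additive constant would be best possible. Can the dependence on $r$ in Theorem \ref{thm:sheets} be made polynomial?
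\end{ques}

\begin{ques}
\textbf{One exact side:} Can the covering in Theorem \ref{thm:main} be chosen to be one-sided Ramanujan as well?
\end{ques}

\end{document}
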